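\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}{Proposition}[section]
\theoremstyle{definition}
\newtheorem{defn}{Definition}[section]
\newtheorem{rem}{Remark}[section]
\numberwithin{equation}{section}
\def\R{\mathbb R}
\def\P{\mathbb P}
\def\pa{\partial}
\def\vep{\varepsilon}
\def\la{\lambda}
\def\ov{\overline}
\def\U{\mathcal U}
\def\Orb{\mathcal O}
\def\A{\mathcal A}
\def\W{\mathcal W}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\curl}{curl}

\title{Exact boundary controllability for multi-D quasilinear hyperbolic systems with vanishing characteristic speeds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We characterize, in every space dimension, the symmetrizable quasilinear hyperbolic systems with constant multiplicities which are locally exactly controllable from the boundary near a constant state. Controllability in $H^s$ holds if and only if no frequency direction keeps a zero group velocity at all the states accessible through small plane simple waves. The sufficient part extends to arbitrary multiplicities. It covers systems whose linearization is uncontrollable at every constant state. As applications, the compressible Euler equations and the equations of ideal compressible magnetohydrodynamics can be steered between neighborhoods of any two constant states.
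\end{abstract}

\noindent{\bf Keywords:}\quad Symmetrizable hyperbolic system, vanishing group velocity, exact boundary controllability, return method, microlocal defect measure

\noindent{\bf 2020 MR Subject Classification:}\quad 35L50, 35L60, 93B05, 93C20

\section{Introduction and main results}

In one space dimension, a quasilinear hyperbolic system is locally exactly controllable from the boundary if its characteristic speeds do not vanish (Li and Rao \cite{LiRao}). Coron, Glass and Wang \cite{CGW} allowed one speed to vanish, provided that simple waves of the other families can move it away from zero. For identically zero speeds, see \cite{LiYu} (with internal controls) and \cite{HuWang}. For one-dimensional entropy solutions, see \cite{Glass,ZLH}.

Much less is known in several dimensions. Quasilinear wave equations are treated in \cite{Yao,ZhouLei}. For linear first order symmetric systems, Li, L\"u, Wang and Yang \cite{LLWY} prove exact controllability when all the waves travel down the gradient of one weight function; in gas dynamics, this requires a supersonic flow. Yang \cite{Yang} stabilizes quasilinear systems with a noncharacteristic boundary when the linearized system has a strict Lyapunov function. The compressible Euler equations with a force acting everywhere are studied in \cite{Nersisyan}, and dissipative compressible magnetohydrodynamics in \cite{Tao}. To our knowledge, no general controllability theorem is available for first order quasilinear systems in dimension $d\ge2$. Here we give a necessary and sufficient condition.

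Let $\Omega\subset\R^d$, $d\geq 1$, be a bounded Lipschitz domain, and let $s>d/2+1$ be an integer. We study
\begin{equation}\label{sys}
\pa_t u+\sum_{j=1}^d A_j(u)\pa_j u=0,\quad (t,x)\in[0,T]\times\Omega,
\end{equation}
where $A_j\in C^\infty(\U;\R^{n\times n})$ and $\U\subset\R^n$ is open. The system is assumed to be symmetrizable: there is a smooth, symmetric, positive definite matrix $M_0(u)$ such that the matrices $M_j:=M_0A_j$ are symmetric. By a \emph{solution} we mean a function
\[
u\in C^0([0,T];H^s(\Omega))\cap C^1([0,T];H^{s-1}(\Omega)),\qquad u([0,T]\times\ov\Omega)\subset\U,
\]
which satisfies \eqref{sys}. As in \cite{CGW}, no boundary condition is written. The control is the trace of $u$ on $\pa\Omega$; by the energy inequality, this trace and the initial data determine $u$.

Set $A(u,\xi):=\sum_j\xi_jA_j(u)$. The system has \emph{constant multiplicities} if the number of distinct eigenvalues of $A(u,\xi)$ does not depend on $u\in\U$ and $\xi\ne0$. In that case the eigenvalues $\la_1<\la_2<\cdots$ and the eigenprojectors $\Pi_m$ are smooth, and
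\begin{equation}\label{group}
\Pi_m(u,\xi)A(u,\eta)\Pi_m(u,\xi)=\big(\eta\cdot\nabla_\xi\la_m(u,\xi)\big)\Pi_m(u,\xi),\quad\forall\eta\in\R^d.
\end{equation}
The vector $\nabla_\xi\la_m$ is the group velocity. We assume constant multiplicities only where we say so.

\begin{defn}
A \emph{simple wave curve} is a smooth curve $\gamma:[0,1]\to\U$ such that
\begin{equation}\label{swc}
A(\gamma,\omega)\gamma'=\sigma\gamma'
\end{equation}
for a fixed unit vector $\omega$ and a smooth, nowhere vanishing function $\sigma$. A \emph{chain} is a finite concatenation of such curves. The \emph{orbit} $\Orb(u)$ is the set of states joined to $u$ by a chain. We write $\Orb_\delta(u)$ when the chains are required to stay in the open ball of center $u$ and radius $\delta$.
\end{defn}

\begin{defn}
A direction $\xi\ne0$ is \emph{non-stationary} at $u$ if, for some $\eta\in\R^d$, the matrix $M_0(u)A(u,\eta)$ is positive definite on $\ker A(u,\xi)$. Otherwise it is \emph{stationary}.
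\end{defn}

In particular, $\xi$ is non-stationary if $A(u,\xi)$ is invertible. Non-stationarity is the microhyperbolicity condition of spectral theory \cite{Ivrii}. It holds if and only if
\begin{equation}\label{micro}
M_0(u)A(u,\eta)+C\,A(u,\xi)^{tr}A(u,\xi)>0\quad\text{for some }\eta\in\R^d,\ C\ge 0,
\end{equation}
so it is an open condition in $(u,\xi)$. For constant multiplicities, \eqref{group} and Euler's identity $\la_m=\xi\cdot\nabla_\xi\la_m$ show that $\xi$ is stationary at $u$ if and only if $\nabla_\xi\la_m(u,\xi)=0$ for some $m$.

Given $u^*\in\U$, our hypothesis is:
\begin{itemize}
\item[{\bf (H)}:] for every $\delta>0$ and every $\xi\neq0$, there is a state in $\Orb_\delta(u^*)$ at which $\xi$ is non-stationary.
\end{itemize}
This state may depend on $\xi$. Our main result is the following.

\begin{thm}\label{thm1}
Assume \emph{(H)}. Then, for every $\delta>0$, there are $T>0$ and $\nu>0$ with the following property. Whenever
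\[
\|\varphi-u^*\|_{H^s(\Omega)}\le\nu,\qquad\|\psi-u^*\|_{H^s(\Omega)}\le\nu,
\]
system \eqref{sys} has a solution such that
\[
u(0)=\varphi,\qquad u(T)=\psi,\qquad\|u(t)-u^*\|_{H^s(\Omega)}\le\delta,\quad\forall t\in[0,T].
\]
Conversely, if the system has constant multiplicities and this conclusion holds, then \emph{(H)} is true.
\end{thm}

We deduce it from a statement about two states which may be far apart.

\begin{thm}\label{thm2}
Let $u^-,u^+\in\U$.
\begin{itemize}
\item[(i)] Let $\Gamma$ be a chain from $u^-$ to $u^+$ such that no direction is stationary at all the points of $\Gamma$. For every $\delta>0$ there are $T,\nu>0$ such that, if $\|\varphi-u^-\|_{H^s(\Omega)}\le\nu$ and $\|\psi-u^+\|_{H^s(\Omega)}\le\nu$, then \eqref{sys} has a solution with
\[
u(0)=\varphi,\qquad u(T)=\psi,\qquad\min_{a\in\Gamma}\|u(t)-a\|_{H^s(\Omega)}\le\delta,\quad\forall t\in[0,T].
\]
\item[(ii)] Assume constant multiplicities. Every solution with $u(0)=u^-$ takes its values in $\Orb(u^-)$. If some direction is stationary at all the points of $\Orb(u^-)$, then the final states of all these solutions, for all $T>0$, form a meagre subset of $H^s(\Omega)$.
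\end{itemize}
\end{thm}

Suppose that no direction is stationary on a whole orbit. By \eqref{micro} and the compactness of the sphere, there are finitely many states of this orbit such that every direction is non-stationary at one of them. Any two points of the orbit are joined by a chain visiting these states. Hence, for constant multiplicities, \emph{a neighborhood of $u^-$ can be steered onto a neighborhood of $u^+$ if and only if $u^+\in\Orb(u^-)$ and no direction is stationary on the whole of $\Orb(u^-)$}. Theorem \ref{thm1} follows from Theorem \ref{thm2} by taking $u^\pm=u^*$ and replacing $\U$ by a small ball.

For constant multiplicities, (H) can be read off the coefficients.

\begin{prop}\label{prop-check}
Assume constant multiplicities. Let $Y_1,\dots,Y_{nd}$ be the columns of the matrices $A_1,\dots,A_d$, seen as vector fields on $\U$.
\begin{itemize}
\item[(a)] The sets $\Orb(u)$ are the orbits of these vector fields. Every solution of $\dot z=\sum_i\alpha_i(t)Y_i(z)$ with continuous $\alpha_i$ stays in one orbit.
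\item[(b)] \emph{(H)} holds if, for every $m$ and every $\xi\ne0$, there are $k\ge0$ and $i_1,\dots,i_k$ such that
\[
\big(Y_{i_1}\cdots Y_{i_k}\nabla_\xi\la_m\big)(u^*,\xi)\ne0.
\]
If the $A_j$ are analytic, this condition is equivalent to \emph{(H)}.
\item[(c)] If the Lie algebra generated by the $Y_i$ spans $\R^n$ at $u^*$, then \emph{(H)} holds if and only if none of the functions $u\mapsto\nabla_\xi\la_m(u,\xi)$, $\xi\neq 0$, vanishes identically near $u^*$.
\end{itemize}
\end{prop}

\begin{proof}
By Sussmann's theorem \cite{Sussmann}, each orbit of a family of smooth vector fields is an immersed submanifold to which the fields are tangent. Hence a solution of a time-dependent linear combination of the fields stays in one orbit. Consider the columns of the matrices $\la_m(u,e_j)\Pi_m(u,e_j)=A_j(u)\Pi_m(u,e_j)$. They are combinations of the $Y_i$, and conversely, so both families have the same orbits. Their non-constant integral curves are simple wave curves, since $\la_m$ cannot vanish along such a curve. Finally, a simple wave curve satisfies $\gamma'=\sigma^{-1}A(\gamma,\omega)\gamma'$, which is a combination of the $Y_i(\gamma)$. This proves (a).

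Orbits are connected and distinct eigenvalues do not meet. So (H) fails if and only if, for some $\delta$, $m$ and $\xi$, the function $\nabla_\xi\la_m(\cdot,\xi)$ vanishes on $\Orb_\delta(u^*)$. All the iterated derivatives in (b) then vanish at $u^*$. In the analytic case, the set where they all vanish is invariant under the flows of the $Y_i$, which gives the converse. Part (c) follows from the Chow--Rashevskii theorem.
\end{proof}

\begin{rem}
For a strictly hyperbolic system with $d=1$, the hypothesis of \cite{CGW} implies (H). That paper also asks what happens when a speed is identically zero. Theorem \ref{thm2}(ii) shows that exact controllability in $H^s$ then fails, in every dimension. It does not exclude results with a loss of derivatives.
\end{rem}

\begin{rem}
The control acts on the whole boundary, and we do not estimate $T$. The converse statement needs an assumption on the multiplicities: for $d=2$, the system $\pa_tu+\operatorname{diag}(1,-1)\pa_1u=0$ is controllable, although $e_2$ is always stationary.
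\end{rem}

We use Coron's return method \cite{Coron92,Coron}, with a trajectory made of simple waves as in \cite{CGW}. In that paper the trajectory reaches a constant state with a controllable linearization. In several dimensions there may be no such state (Model 3 below), so the waves must be followed through the whole chain. By scaling, a long time on $\Omega$ amounts to a fixed time on a very small ball. The only obstruction is then a wave concentrated on the line $x=0$, and such a wave has zero time frequency. The key point is that a plane wave with nonzero speed cannot refract it without changing this time frequency. It therefore keeps one direction $\xi$, which must be stationary all along the chain.

We carry this out with the defect measures of G\'erard and Tartar \cite{Gerard,Tartar}. Their use in control theory goes back to \cite{Lebeau}; see \cite{BurqLebeau} for systems and \cite{BDL} for Lipschitz perturbations of the coefficients. The negative result uses wave packets, in the spirit of \cite{Ralston}.

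Section 2 contains the construction of the trajectory. The two parts of Theorem \ref{thm2} are proved in Sections 3 and 4. Section 5 is devoted to examples, and Appendix A to the constraint $\dv B=0$ of magnetohydrodynamics. The letter $C$ stands for various positive constants.

\section{Construction of the trajectory $\ov u$}

Since the domain will be rescaled to a small ball, the equation is only needed near $x=0$. No smallness of the waves is required.

\begin{prop}\label{prop-traj}
Let $\Gamma$ be a chain from $u^-$ to $u^+$. There are $T_0,r_0>0$ and a function $\ov u\in C^\infty(\R\times\R^d)$, with bounded derivatives and with values in a compact subset of $\U$, such that:
\begin{itemize}
\item[(a)] $\ov u$ satisfies the equation in \eqref{sys} for $|x|<r_0$;
\item[(b)] $\ov u=u^-$ for $t\le0$, $\ov u=u^+$ for $t\ge T_0$, and the image of $t\mapsto\ov u(t,0)$ is $\Gamma$;
\item[(c)] for some real functions $\kappa_j$,
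\begin{equation}\label{plane}
\pa_j\ov u(t,0)=\kappa_j(t)\,\pa_t\ov u(t,0),\quad j=1,\dots,d.
\end{equation}
\end{itemize}
\end{prop}

\begin{proof}
First let $\Gamma$ be a single curve \eqref{swc}. Take $g\in C^\infty(\R;[0,1])$ equal to $0$ on $(-\infty,1/3]$ and to $1$ on $[2/3,\infty)$. For $|x|$ small and all $t$, the equation
\[
\theta=g\Big(t-\frac{x\cdot\omega}{\sigma(\theta)}\Big)
\]
has a unique solution $\theta(t,x)\in[0,1]$, by the contraction principle. This solution is smooth. It equals $0$ for $t\le1/6$ and $1$ for $t\ge5/6$, and $\theta(t,0)=g(t)$. Differentiation gives $\nabla_x\theta=-\sigma(\theta)^{-1}\omega\,\pa_t\theta$. So $U:=\gamma(\theta)$ satisfies \eqref{plane}, and
\[
\pa_tU+\sum_jA_j(U)\pa_jU=\pa_t\theta\,\big(\gamma'-\sigma^{-1}A(\gamma,\omega)\gamma'\big)=0.
\]
For a general chain, we place these solutions on consecutive unit time intervals. We obtain a smooth solution $U$ on $\R\times\{|x|<r_1\}$ for some $r_1>0$. Finally we set $\ov u(t,x):=U(t,\chi_0(x)x)$, where $\chi_0\in C_0^\infty(\{|x|<r_1\};[0,1])$ equals $1$ near $0$.
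\end{proof}

\section{Proof of Theorem \ref{thm2}(i)}

Let $\Gamma$ be as in Theorem \ref{thm2}(i), let $\ov u$ be given by Proposition \ref{prop-traj}, and set $Q:=(0,T_0)\times\R^d$. We write $\pa_0=\pa_t$ and $\dv M(a):=\sum_{j=0}^d\pa_j(M_j(a))$. The first proposition says that no wave can stand still on the line $x=0$.

\begin{prop}\label{prop-conc}
Let $a_k-\ov u\to0$ in $W^{1,\infty}(Q)$, and set $P_k:=\sum_{j=0}^dM_j(a_k)\pa_j$. Let $(z_k)$ be bounded in $L^2(Q;\mathbb C^n)$. Assume that
\begin{gather}
\|z_k\|_{L^2(Q\cap\{|x|>\vep\})}\to0,\quad\forall\vep>0,\label{conc}\\
f_k:=P_kz_k=\sum_lq_{k,l}(D_x)(C_lz_k)+o(1)\quad\text{in }L^2(Q).\label{rhs}
\end{gather}
Here the sum has a fixed finite number of terms, the $q_{k,l}(D_x)$ are uniformly bounded matrix Fourier multipliers, and the matrices $C_l(t,x)$ are smooth and bounded with all their derivatives. Then $z_k\to0$ in $L^2(I\times\R^d)$ for every compact $I\subset(0,T_0)$.
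\end{prop}

\begin{proof}
Write $X=(t,x)$, $\zeta=(\tau,\xi)$, and
\[
P:=\sum_{j=0}^dM_j(\ov u)\pa_j,\qquad p(X,\zeta):=M_0(\ov u)\big(\tau+A(\ov u,\xi)\big).
\]
By \eqref{conc}, $z_k\rightharpoonup0$. By Rellich's theorem, $\theta z_k\to0$ in $H^{-1}(\R^{1+d})$ for all $\theta\in C_0^\infty(0,T_0)$.

We call \emph{test operator} a classical pseudodifferential operator of order $0$ on $\R^{1+d}$, with symbol bounds uniform in $X$, multiplied on both sides by functions in $C_0^\infty(0,T_0)$. By \cite{Gerard,Tartar}, along a subsequence there are a Radon measure $\mu\ge0$ on $Q\times S^d$ and Hermitian matrices $N(X,\zeta)\ge0$, $\tr N=1$, such that
\[
\langle\mathcal Bz_k,z_k\rangle\to\int\tr(bN)\,d\mu
\]
for every test operator $\mathcal B$ with principal symbol $b$. By \eqref{conc}, no mass escapes to infinity and $\mu$ is carried by $\{x=0\}$. It suffices to prove that $\mu=0$.

The coefficients of $P_k-P$ tend to $0$ in $W^{1,\infty}$. Hence $Pz_k\to0$ in $H^{-1}_{loc}$, and therefore
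\begin{equation}\label{char}
pN=0\quad\mu\text{-a.e.}
\end{equation}
Now let $\mathcal B$ be scalar, with real principal symbol $b$. As $P_k^*=-P_k-\dv M(a_k)$, Friedrichs' lemma gives
\[
\langle\mathcal Bf_k,z_k\rangle+\langle\mathcal Bz_k,f_k\rangle=\big\langle\big([\mathcal B,P_k]-\dv M(a_k)\,\mathcal B\big)z_k,z_k\big\rangle.
\]
Calder\'on's commutator estimate $\|[\mathcal B,c]\pa_j\|_{L^2\to L^2}\le C\|c\|_{W^{1,\infty}}$ (see \cite[Section 3.6]{Taylor}) shows that $[\mathcal B,P_k-P]\to0$ in norm. With $\{b,p\}=\pa_\zeta b\cdot\pa_Xp-\pa_Xb\cdot\pa_\zeta p$, we obtain
\begin{equation}\label{ident}
\int\tr\big((\{b,p\}-b\dv M(\ov u))N\big)\,d\mu=\lim_{k\to\infty}\big(\langle\mathcal Bf_k,z_k\rangle+\langle\mathcal Bz_k,f_k\rangle\big).
\end{equation}
If $b=0$ $\mu$-a.e., then $\mathcal Bz_k$ and $\mathcal B^*z_k$ tend to $0$ in $L^2$, and \eqref{ident} reduces to
\begin{equation}\label{ident0}
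\int\tr(\{b,p\}N)\,d\mu=0.
\end{equation}
Below, $c$ is an arbitrary real function in $C_0^\infty(Q\times S^d)$, and symbols are homogeneous of degree $0$ in $\zeta$.

\emph{Step 1: the waves are stationary.} Take $b=x_jc$ in \eqref{ident0}. On $\{x=0\}$ we have $\{b,p\}=-cM_j(\ov u)$. Hence
\begin{equation}\label{vel}
\tr(M_j(\ov u)N)=0\quad\mu\text{-a.e.},\quad j=1,\dots,d.
\end{equation}
The trace of \eqref{char} now reads $\tau\tr(M_0N)=0$. So $\tau=0$ and $A(\ov u,\xi)N=0$, $\mu$-a.e. Together with \eqref{vel}, this shows that any matrix of the form \eqref{micro}, multiplied by $N$, has zero trace. Such a matrix cannot be positive definite. Thus
\begin{equation}\label{supp}
\mu\text{-a.e.},\quad x=0,\quad\tau=0,\quad\text{and }\xi\text{ is stationary at }\ov u(t,0).
\end{equation}

\emph{Step 2: there is no refraction.} We may now take $b=c\,\tau/|\zeta|$ in \eqref{ident0}. On $\{\tau=0,\ |\zeta|=1\}$ we have $\{b,p\}=c\,\pa_tp$. Hence $\tr(\pa_tp\,N)=0$, $\mu$-a.e. The symbol $p$ depends on $X$ only through $\ov u$, so \eqref{plane} gives $\pa_{x_j}p=\kappa_j\pa_tp$ on $\{x=0\}$. Therefore
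\begin{equation}\label{norefr}
\tr(\pa_{X_j}p\,N)=0\quad\mu\text{-a.e.},\quad j=0,\dots,d.
\end{equation}

\emph{Step 3: propagation at a fixed direction.} Let $\beta\in C^\infty(S^d)$ and $\theta\in C_0^\infty(0,T_0)$ be real. Extend $\beta$ smoothly to $\R^{1+d}$, homogeneous of degree $0$ for $|\zeta|\ge1$. Take $\mathcal B=E^*E$ in \eqref{ident}, where $E:=\beta(D)\theta(t)$. The operator $E$ commutes with $q_{k,l}(D_x)$, and $[\beta(D),C_l]$ has order $-1$. So \eqref{rhs} gives
\[
\|Ef_k\|_{L^2}\le C\|Ez_k\|_{L^2}+o(1),
\]
with $C$ independent of $\theta$ and $\beta$. Moreover,
\[
\{b,p\}=\theta^2\pa_\zeta(\beta^2)\cdot\pa_Xp-(\theta^2)'\beta^2M_0(\ov u),
\]
and the first term does not contribute, by \eqref{norefr}. Let $e$ be the image of the measure $\beta^2\tr(M_0N)\,\mu$ under the projection on the $t$ axis. Since $\tr(M_0N)$ is bounded from below, we have proved that
\[
|\langle e',\theta^2\rangle|\le C\langle e,\theta^2\rangle.
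\]
Every nonnegative test function is a limit of squares of test functions. Hence $-Ce\le e'\le Ce$ in the sense of distributions. In particular, if $e$ vanishes on an open interval, it vanishes on $(0,T_0)$.

Let $|\xi_0|=1$. By the assumption on $\Gamma$ and \eqref{micro}, there is an open interval $J\subset(0,T_0)$ such that all the directions near $\xi_0$ are non-stationary at $\ov u(t,0)$ for all $t\in J$. If $\beta$ is supported close to $(0,\xi_0)$, then $e=0$ on $J$ by \eqref{supp}. Hence $e=0$. As $\xi_0$ is arbitrary and $\mu$ is carried by $\{\tau=0\}$, we conclude that $\mu=0$.
\end{proof}

We next control the linear equations near $\ov u$. In the rest of this section $H^s=H^s(\R^d;\R^n)$. Let
\[
\W_r:=\big\{w:\ \|w\|_{L^\infty(0,T_0;H^s)}+\|\pa_tw\|_{L^\infty(0,T_0;H^{s-1})}\le r\big\}.
\]
The elements of $\W_r$ have norm at most $Cr$ in $W^{1,\infty}(Q)$. For $r$ small and $w\in\W_r$, set
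\[
\A_wv:=\sum_{j=1}^dA_j(\ov u+w)\pa_jv+Z_wv,\qquad Z_wv:=\sum_{j=1}^d\Big(\int_0^1DA_j(\ov u+\theta w)v\,d\theta\Big)\pa_j\ov u.
\]
Then
\begin{equation}\label{diff}
\A_vv=\sum_jA_j(\ov u+v)\pa_j(\ov u+v)-\sum_jA_j(\ov u)\pa_j\ov u.
\end{equation}

\begin{prop}\label{prop-lin}
There are $h\in(0,r_0)$, $r>0$ and $C_0>0$ with the following property. For all $w\in\W_r$ and $v_0,v_1\in H^s$, there are $v\in C^0([0,T_0];H^s)$ and $f\in L^\infty(0,T_0;H^s)$ such that
\begin{gather*}
\pa_tv+\A_wv=f,\qquad f=0\text{ for }|x|<h,\qquad v(0)=v_0,\quad v(T_0)=v_1,\\
\|v\|_{L^\infty H^s}+\|\pa_tv\|_{L^\infty H^{s-1}}+\|f\|_{L^\infty H^s}\le C_0(\|v_0\|_{H^s}+\|v_1\|_{H^s}).
\end{gather*}
\end{prop}

\begin{proof}
Fix $\chi\in C_0^\infty(\R^d)$ equal to $1$ on the unit ball, and set
\[
\chi_h(x):=\chi(x/h),\qquad\Lambda_h:=(1-h^2\Delta)^{s/2},\qquad K_h:=\Lambda_h\chi_h\Lambda_h^{-1}.
\]
The operator $K_h$ is conjugate to $K_1$ by a dilation, so it is bounded on $L^2$ uniformly in $h$. The kernel of $\Lambda_1^{-1}$ and its derivatives decay exponentially at infinity. Hence $\|K_1\mathbf 1_{\{|x|>L\}}\|\to0$ as $L\to\infty$, and so
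\begin{equation}\label{tight}
\|\mathbf 1_{\{|x|>\vep\}}K_h^*\|_{L^2\to L^2}\to0\quad\text{as }h\to0,\quad\forall\vep>0.
\end{equation}
Write $\Lambda_h\A_w\Lambda_h^{-1}=\sum_jA_j(\ov u+w)\pa_j+\mathcal R_{h,w}$. The semiclassical calculus gives, in the operator norm on $L^2$ and uniformly in $t$,
\begin{equation}\label{R0}
\mathcal R_{h,0}=Z_0+\sum_{j,l=1}^d\pa_l(A_j(\ov u))\,q_{jl}(hD_x)+O(h),\qquad q_{jl}(\xi)=\frac{s\,\xi_j\xi_l}{1+|\xi|^2}.
\end{equation}
The Kato--Ponce estimate \cite{KatoPonce} gives $\|[\Lambda_h,c]\pa_j\Lambda_h^{-1}\|_{L^2\to L^2}\le C_h\|c\|_{H^s}$. With the usual product and composition estimates in $H^s$, we get
\begin{equation}\label{Rw}
\|\mathcal R_{h,w}-\mathcal R_{h,0}\|_{L^2\to L^2}\le C_h\,r,\quad\forall w\in\W_r.
\end{equation}

We look for $f=(1-\chi_h)\Lambda_h^{-1}g$ with $g\in L^\infty(0,T_0;L^2)$. The equation for $y:=\Lambda_hv$ and its adjoint are
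\begin{gather}
\pa_ty+\sum_jA_j(\ov u+w)\pa_jy+\mathcal R_{h,w}y=(I-K_h)g,\label{eqy}\\
\pa_tz+\sum_j\pa_j\big(A_j(\ov u+w)^{tr}z\big)=\mathcal R_{h,w}^*z.\label{eqz}
\end{gather}
These are bounded perturbations of symmetrizable systems with Lipschitz coefficients. They are well posed in $C^0([0,T_0];L^2)$ in both time directions \cite[Chapter 2]{BS}. We claim that there are $h<r_0$, $r$ and $C$ such that, for all $w\in\W_r$, the solutions of \eqref{eqz} satisfy
\begin{equation}\label{obs}
\|z(T_0)\|_{L^2}\le C\int_0^{T_0}\|(I-K_h^*)z(t)\|_{L^2}\,dt.
\end{equation}
This implies the proposition. Indeed, for $y(0)=0$, the map $g\mapsto y(T_0)$ is the adjoint of the map $z(T_0)\mapsto(I-K_h^*)z\in L^1(0,T_0;L^2)$. By \eqref{obs} and the Hahn--Banach theorem, it is onto, with a bound on $g$ independent of $w$. The bounds on $v$ and $\pa_tv$ follow from the equation.

Suppose that the claim is false. Take $h_k=1/k$, and $r_k>0$ with $(1+C_{h_k})r_k\le1/k$. For large $k$ there are $w_k\in\W_{r_k}$ and solutions $z_k$ of \eqref{eqz} such that $\|z_k(T_0)\|_{L^2}=1$, while the integral in \eqref{obs} tends to $0$. By \eqref{R0} and \eqref{Rw}, the operators $\mathcal R_{h_k,w_k}$ are uniformly bounded. The energy estimate then gives
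\begin{equation}\label{energy}
C^{-1}\le\|z_k(t)\|_{L^2}\le C,\quad\forall t\in[0,T_0].
\end{equation}
Hence $z_k-K_{h_k}^*z_k\to0$ in $L^2(Q)$, and \eqref{conc} follows from \eqref{tight}. Set $a_k:=\ov u+w_k$ and $\tilde z_k:=M_0(a_k)^{-1}z_k$. As $A_j^{tr}M_0=M_j$, equation \eqref{eqz} becomes
\[
P_k\tilde z_k=\big(\mathcal R_{h_k,w_k}^*M_0(a_k)-\dv M(a_k)\big)\tilde z_k.
\]
By \eqref{R0} and \eqref{Rw}, the right-hand side has the form \eqref{rhs}. Proposition \ref{prop-conc}, applied to $\tilde z_k$, contradicts \eqref{energy}.
\end{proof}

\noindent{\bf Proof of Theorem \ref{thm2}(i).}
Let $0<r'\le r$, and let $v_0,v_1$ satisfy
\begin{equation}\label{small}
C_0(\|v_0\|_{H^s}+\|v_1\|_{H^s})\le r'.
\end{equation}
The set $\W_{r'}$ is convex, and it is compact for locally uniform convergence on $\ov Q$. For $w\in\W_{r'}$, let $F(w)$ be the set of all $v\in\W_{r'}$ such that $v(0)=v_0$, $v(T_0)=v_1$, and $f:=\pa_tv+\A_wv$ satisfies
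\[
f=0\text{ for }|x|<h,\qquad\|f\|_{L^\infty H^s}\le r'.
\]
This set is convex, and it is nonempty by Proposition \ref{prop-lin}. The graph of $F$ is closed, since one can pass to the limit in $f$ in the sense of distributions. By the Kakutani--Fan--Glicksberg theorem \cite{Fan,Glicksberg}, there is $v\in F(v)$.

The function $\Lambda_hv$ solves a linear equation of the type \eqref{eqy}, with data in $L^2$ and source in $L^\infty L^2$. So $v\in C^0([0,T_0];H^s)$. By \eqref{diff} and Proposition \ref{prop-traj}, $\ov u+v$ satisfies the equation in \eqref{sys} for $|x|<h$. It goes from $u^-+v_0$ to $u^++v_1$.

It remains to rescale. Choose $L$ so large that $\ov\Omega\subset\{|x|<Lh\}$ and
\[
\|\ov u(t,\cdot/L)-\ov u(t,0)\|_{H^s(\Omega)}\le\delta/2,\quad\forall t.
\]
Then choose $r'$ so small that $\|v(t,\cdot/L)\|_{H^s(\Omega)}\le\delta/2$ for all $v\in\W_{r'}$. Let $v_0(\cdot/L)$ and $v_1(\cdot/L)$ be the images of $\varphi-u^-$ and $\psi-u^+$ under a bounded extension operator. If $\nu$ is small, \eqref{small} holds. The function $u(t,x):=(\ov u+v)(t/L,x/L)$ has all the required properties, with $T=LT_0$.\qed

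\section{Proof of Theorem \ref{thm2}(ii)}

In this section the multiplicities are constant. Let $u$ be a solution with $u(0)=u^-$. For each $x$, the curve $t\mapsto u(t,x)$ solves an equation $\dot z=\sum_i\alpha_i(t)Y_i(z)$, whose coefficients are the components of $-\nabla u(t,x)$. By Proposition \ref{prop-check}(a), it stays in $\Orb(u^-)$.

Assume now that $\xi$ is stationary on $\Orb(u^-)$. As the orbit is connected, there is one index $m$ such that $\la_m(\cdot,\xi)$ and $\nabla_\xi\la_m(\cdot,\xi)$ vanish on it. Define the smooth matrices
\[
\Pi(u):=\Pi_m(u,\xi),\qquad G(u):=\sum_{l\ne m}\frac{\Pi_l(u,\xi)}{\la_l(u,\xi)-\la_m(u,\xi)}.
\]
On $\Orb(u^-)$ we have, using \eqref{group},
\begin{equation}\label{alg}
\Pi A(u,\xi)=0,\qquad GA(u,\xi)=I-\Pi,\qquad\Pi A_j\Pi=0.
\end{equation}

Let $(\U_\ell)_{\ell\ge1}$ be an exhaustion of $\U$ by compact sets. Let $\mathcal E_\ell$ be the set of final states of the solutions on $[0,\ell]$ which start from $u^-$, take values in $\U_\ell$, and satisfy $\|u(t)\|_{H^s(\Omega)}\le\ell$. One can wait at $u^-$ before starting, so every reachable state belongs to some $\mathcal E_\ell$. We shall prove that each $\mathcal E_\ell$ is nowhere dense.

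We may assume that $0\in\Omega$. Fix a real $\phi\in C_0^\infty(\R^d)$ with $\|\phi\|_{L^2}=1$, and set $\phi_h(x):=h^{-d/6}\phi(h^{-1/3}x)$.

\begin{prop}\label{prop-packet}
For every $\ell$ and every multi-index $\alpha$ with $|\alpha|=s$,
\begin{equation}\label{packet}
\lim_{h\to0}\ \sup_{\psi\in\mathcal E_\ell}\Big|\Pi(\psi(0))\int_\Omega e^{i\xi\cdot x/h}\phi_h\,\pa^\alpha\psi\,dx\Big|=0.
\end{equation}
\end{prop}

\begin{proof}
All the estimates below are uniform over the solutions $u$ which define $\mathcal E_\ell$. These solutions are bounded in $L^\infty H^s$, and $\pa_tu$ is bounded in $L^\infty H^{s-1}$. By interpolation and Sobolev embedding, $u$ and $\nabla u$ are bounded and equicontinuous in $(t,x)$.

Let $y:=(\pa^\alpha u)_{|\alpha|=s}$, and let $A_j$, $\Pi$ and $G$ act on each block of $y$. Differentiating \eqref{sys}, we find
\begin{equation}\label{ys}
\pa_ty+\sum_jA_j(u)\pa_jy+Z(u,\nabla u)y=F,\qquad y(0)=0.
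\end{equation}
Here $Z$ is a smooth matrix function. The remainder $F$ is a sum of products of a smooth function of $u$ and of derivatives of $\nabla u$, of orders $b_i\le s-2$ with $\sum b_i\le s-1$. Factors with $b_i=0$ are bounded. Since $s-1>d/2$, each of the other factors is bounded in some $L^{q_i}$ with $1/q_i<b_i/(2s-2)$. Hence $F$ is bounded in $L^\infty(0,\ell;L^q)$ for some $q>2$.

For a row vector or a matrix $\Psi(t,x)$, let
\[
\mathcal T\Psi:=\pa_t\Psi+\sum_j\pa_j(\Psi A_j(u))-\Psi Z(u,\nabla u).
\]
If $\Psi$ is of class $C^1$ and compactly supported in $\Omega$, then \eqref{ys} gives
\begin{equation}\label{dual}
\int_\Omega\Psi(\ell)y(\ell)\,dx=\int_0^\ell\!\!\int_\Omega\big((\mathcal T\Psi)y+\Psi F\big)\,dx\,dt.
\end{equation}

The matrix $E:=\mathcal T(\Pi(u))$ is a continuous function of $(u,\nabla u)$. Given $\vep\in(0,1)$, mollification in time provides $E_\vep(t)$ with $|E_\vep(t)-E(t,0)|\le\vep$ and $|E_\vep'|\le C_\vep$. Let $\Pi^0(t):=\Pi(u(t,0))$. Given a unit row vector $a_1$, let $a(t)$ solve
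\[
a'=-aE_\vep\Pi^0,\qquad a(\ell)=a_1.
\]
It is bounded independently of $\vep$. We choose $\Psi:=e^{i\xi\cdot x/h}(\Psi_0+ih\Psi_1)$, where
\[
\Psi_0:=\phi_h\,a\,\Pi(u),\qquad\Psi_1:=\Big(\sum_j\pa_j\phi_h\,a\,\Pi(u)A_j(u)+\phi_h\,aE_\vep\Big)G(u).
\]
As $u$ takes its values in $\Orb(u^-)$, the identities \eqref{alg} apply. They give
\begin{align*}
e^{-i\xi\cdot x/h}\,\mathcal T\Psi&=\mathcal T\Psi_0-\Psi_1A(u,\xi)+ih\mathcal T\Psi_1\\
&=\phi_h\,a\big(E-E_\vep+E_\vep(\Pi(u)-\Pi^0)\Pi(u)\big)+ih\mathcal T\Psi_1.
\end{align*}
The support of $\phi_h$ shrinks to $\{0\}$, and $h\|\mathcal T\Psi_1\|_{L^2}\le Ch^{1/3}+C_\vep h$. So $\|\mathcal T\Psi\|_{L^2}\le C\vep+o(1)$ as $h\to0$, uniformly in $t$. Also $\|\Psi\|_{L^{q'}}\to0$, because $q'<2$. Finally,
\[
\Psi(\ell)=e^{i\xi\cdot x/h}\phi_h\,a_1\Pi^0(\ell)+o(1)\quad\text{in }L^2.
\]
We insert these estimates in \eqref{dual}, and let $h\to0$ and then $\vep\to0$. Since $a_1$ is arbitrary, \eqref{packet} follows.
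\end{proof}

\noindent{\bf Proof of Theorem \ref{thm2}(ii).}
For fixed $h$, the expression in \eqref{packet} is continuous with respect to $\psi\in H^s(\Omega)$. So \eqref{packet} remains true on the closure of $\mathcal E_\ell$. Suppose that $\psi_0$ is an interior point of this closure. Take a real vector $\mathbf r\ne0$ in the range of $\Pi(\psi_0(0))$, and set
\[
\psi_h:=\psi_0+h^s\phi_h(x)\sin(\xi\cdot x/h)\,\mathbf r.
\]
Then $\psi_h(0)=\psi_0(0)$ and $\|\psi_h-\psi_0\|_{H^s}\le C|\mathbf r|$. If $|\mathbf r|$ is small, $\psi_h$ lies in the closure of $\mathcal E_\ell$ for all small $h$. Choose $\alpha$ with $|\alpha|=s$ and $\xi^\alpha\ne0$. Since $e^{i\xi\cdot x/h}\phi_h\rightharpoonup0$ in $L^2$ and $\int e^{2i\xi\cdot x/h}\phi_h^2\,dx\to0$, we get
\[
\Big|\Pi(\psi_h(0))\int_\Omega e^{i\xi\cdot x/h}\phi_h\,\pa^\alpha\psi_h\,dx\Big|\longrightarrow\frac12|\xi^\alpha|\,|\mathbf r|\ne0.
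\]
This contradicts \eqref{packet}. Hence each $\mathcal E_\ell$ is nowhere dense.\qed

\section{Some models}

In the two fluid models, $p$ is the pressure, $V$ the velocity and $S$ the entropy. The density $\rho(p,S)$ is smooth on a connected open set, with $\rho>0$ and $\rho_p>0$. We write $D_t:=\pa_t+V\cdot\nabla$.

\medskip
\noindent{\bf Model 1:} compressible Euler equations, $d\ge2$:
\[
\frac{\rho_p}{\rho}D_tp+\dv V=0,\qquad\rho D_tV+\nabla p=0,\qquad D_tS=0.
\]
The eigenvalues are $V\cdot\xi$ and $V\cdot\xi\pm c|\xi|$, with $c^2=1/\rho_p$. They have constant multiplicities, and stationary directions occur at rest and at sonic states.

If $V\ne0$, then $A(u,\omega)$ is invertible for some $\omega$, so $\Orb_\delta(u)$ is a neighborhood of $u$ by Proposition \ref{prop-check}(a). If $V=0$, a short sound wave leads to a state with $V\ne0$. As the set $\{V\ne0\}$ is connected, there is a single orbit. Moreover, for $\xi\neq0$, $\det A(\cdot,\xi)$ does not vanish on any open set.

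Thus (H) holds at every state, and a neighborhood of any constant state can be steered onto a neighborhood of any other. The same argument applies to the isentropic and shallow water equations.

\medskip
\noindent{\bf Model 2:} ideal compressible magnetohydrodynamics, $d=3$:
\begin{equation}\label{mhd}
\begin{aligned}
&\frac{\rho_p}{\rho}D_tp+\dv V=0,&&\rho D_tV+\nabla p+B\times\curl B=0,\\
&D_tB-(B\cdot\nabla)V+B\dv V=0,&&D_tS=0.
\end{aligned}
\end{equation}
The state is $u=(p,V,B,S)$, and $M_0=\operatorname{diag}(\rho_p/\rho,\rho I,I,1)$. The multiplicities are not constant. Physical solutions must also satisfy $\dv B=0$.

\begin{thm}\label{thm-mhd}
Let $\Omega\subset\R^3$ be a smooth bounded domain with connected boundary, let $s\ge3$, and let $u^-,u^+$ be any two constant states. There are $T,\nu>0$ with the following property. If $\varphi$ and $\psi$ have divergence-free magnetic fields, $\|\varphi-u^-\|_{H^s(\Omega)}\le\nu$ and $\|\psi-u^+\|_{H^s(\Omega)}\le\nu$, then \eqref{mhd} has a solution with
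\[
u(0)=\varphi,\qquad u(T)=\psi,\qquad\dv B=0.
\]
If $u^-=u^+$, then for any given $\delta>0$ one can choose $T$, $\nu$ and $u$ so that $\|u(t)-u^-\|_{H^s(\Omega)}\le\delta$ on $[0,T]$.
\end{thm}

\begin{proof}
We show in Appendix A that Theorem \ref{thm2}(i) remains true under the constraint $\dv B=0$, provided that $\omega\cdot B=0$ along each curve of the chain. So it suffices to find such chains. When $\omega\cdot B=0$, there are two explicit kinds of curves, and both preserve this relation:
\begin{itemize}
\item fast waves, with $(p',V',B',S')=(\rho/\rho_p,\,c\,\omega,\,B,\,0)$ and $\sigma=V\cdot\omega+c$, where $c>0$ and $c^2=1/\rho_p+|B|^2/\rho$;
\item contact waves, with $\omega\cdot V'=\omega\cdot B'=p'+B\cdot B'=0$, $S'$ arbitrary, and $\sigma=V\cdot\omega$, provided that $V\cdot\omega\ne0$.
\end{itemize}

Start from any state, and choose $\omega\perp B$ with $V\cdot\omega\ge0$. An arbitrarily short fast wave makes $V\cdot\omega>0$. Now choose $\tilde\omega\perp B$, not parallel to $\omega$, with $V\cdot\tilde\omega>0$. Contact waves in the directions $\omega$ and $\tilde\omega$ produce every small change $V\to V+V_1$, the other components being fixed. This change adds $(V_1\cdot\xi)I$ to $A(u,\xi)$, which becomes invertible for a suitable $V_1$. By compactness of the sphere, every state lies on an arbitrarily small closed chain on which no direction is always stationary.

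It remains to join two given states. If $V\times B\ne0$, we can choose $\omega$ and $\tilde\omega$ as above, depending smoothly on the state. The tangent vectors of the corresponding contact waves span the hyperplane $\{p'+B\cdot B'=0\}$, and the fast wave is transverse to it. By the inverse function theorem, chains reach a whole neighborhood of the state. The set $\{V\times B\ne0\}$ is connected, so any two of its points are joined by a chain. Any other state is joined to this set by a fast wave making $V\cdot\omega>0$, followed, if $B=0$, by a contact wave making $B\ne0$.
\end{proof}

\noindent{\bf Model 3:} a system with no controllable constant state. Let $d=2$, $v\in\R^2$, $b(\theta):=(\cos\theta,\sin\theta)$, and
\begin{equation}\label{model3}
\pa_tv+(b(\theta)\cdot\nabla)v+\begin{pmatrix}\pa_1&\pa_2\\ \pa_2&-\pa_1\end{pmatrix}v=0,\qquad\pa_t\theta+\pa_1\theta=0.
\end{equation}
The first block has the eigenvalues $b(\theta)\cdot\xi\pm|\xi|$, and the larger one has zero group velocity at $\xi=-b(\theta)$. By Theorem \ref{thm2}(ii) applied to this block, the linearized system is not controllable at any constant state, in any time.

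However, $\theta$ can be changed freely by simple waves with $\omega=e_1$. Given $\xi$, choose $\theta$ such that $b(\theta)$ is not parallel to $\xi$. Then $\ker A(u,\xi)$ is contained in the $\theta$ axis, on which $A(u,e_1)=1$. So (H) holds, and \eqref{model3} is locally exactly controllable near every constant state.

\medskip
\noindent{\bf Model 4:} an uncontrollable system. Let $d=n=2$, let $c(u)>0$ be smooth, and consider
\[
\pa_tu+c(u)\begin{pmatrix}2\pa_1&\pa_2\\ \pa_2&0\end{pmatrix}u=0.
\]
This system is strictly hyperbolic, with eigenvalues $c(u)(\xi_1\pm|\xi|)$. Neither of them is identically zero, and any two constant states are joined by a chain. But $e_1$ is stationary at every state. By Theorem \ref{thm2}(ii), the set reachable from any constant state is meagre.

\appendix
\section{The constraint $\dv B=0$}

Consider \eqref{mhd} and a chain as in Theorem \ref{thm2}(i), with $\omega\cdot B=0$ along each curve. We give the changes to Sections 2 and 3 which produce a solution with $\dv B=0$. Vector potentials are used for the same purpose in \cite{Tao}.

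\medskip
\noindent\emph{The trajectory.} In the proof of Proposition \ref{prop-traj}, $\nabla_x\theta$ is parallel to $\omega$. So the magnetic field $B_U$ of $U$ is divergence-free. We extend this component as
\[
B_U(t,0)+\curl(\chi_0\mathbf a),\qquad\mathbf a(t,x):=\int_0^1\big(B_U(t,\tau x)-B_U(t,0)\big)\times\tau x\,d\tau.
\]
The resulting $\ov u$ has all the properties of Proposition \ref{prop-traj}, and its magnetic field is divergence-free on $\R^3$.

\medskip
\noindent\emph{The linear equation.} Let $\P$ act as the Leray projector on the magnetic component, and as the identity on the others. It commutes with $\Lambda_h$ and with multiplication by $M_0$. We replace the equation of Proposition \ref{prop-lin} by
\[
\pa_tv+\P\A_wv=f,\qquad v,f\in\P H^s.
\]
Let $a$ have velocity $V$ and magnetic field $B$. Let $y=\P y$ have velocity $V_1$ and magnetic field $B_1$. The magnetic component of $\sum_jA_j(a)\pa_jy$ is
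\[
-\curl(V\times B_1+V_1\times B)+(B_1\cdot\nabla)V-B_1\dv V+V_1\dv B-(V_1\cdot\nabla)B.
\]
Hence, for a matrix $J(\nabla a)$ which is linear in $\nabla a$,
\begin{equation}\label{leray}
\P\sum_jA_j(a)\pa_jy=\sum_jA_j(a)\pa_jy-(I-\P)J(\nabla a)y.
\end{equation}

Equations \eqref{eqy} and \eqref{eqz} are replaced by their projections on $\P L^2$. As $\P$ commutes with $M_0$, the energy estimates are unchanged. Existence in $\P L^2$ follows by Fourier truncation. Uniqueness and continuity in time follow from \eqref{leray}, which turns these equations into bounded perturbations of the former ones. The function $\tilde z_k=M_0(a_k)^{-1}z_k$ belongs to $\P L^2$, and \eqref{leray} gives
\[
P_k\tilde z_k=\P\big(\mathcal R_{h_k,w_k}^*M_0(a_k)-\dv M(a_k)\big)\tilde z_k+(I-\P)J(\nabla a_k)\tilde z_k.
\]
This is again of the form \eqref{rhs}.

\medskip
\noindent\emph{The cut-off.} On the magnetic component, we replace multiplication by $\chi_h$ with the operator
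\[
B_1\longmapsto\curl\big(\chi_h\curl(-\Delta)^{-1}B_1\big).
\]
It is bounded on $H^s$, because $\curl(-\Delta)^{-1}B_1$ lies in $L^6$ and has its gradient in $H^s$. Its values are divergence-free, and it vanishes on gradients. If $\dv B_1=0$, the result equals $B_1$ for $|x|<h$. So the control $f$ lies in $\P H^s$ and vanishes for $|x|<h$.

The new operator $K_h$ satisfies $K_h=\P K_h\P$, and it is conjugate to $K_1$ by a dilation. The kernel of $\curl(-\Delta)^{-1}\Lambda_1^{-1}$ and all its derivatives are $O(|x|^{-2})$ at infinity, hence square integrable there. So $\|K_1\mathbf 1_{\{|x|>L\}}\|\to0$, and \eqref{tight} holds. The proof of Proposition \ref{prop-lin} now applies as it stands.

\medskip
\noindent\emph{The nonlinear problem.} Since $\pa\Omega$ is connected, a divergence-free field in $H^s(\Omega)$ has a divergence-free extension in $H^s(\R^3)$ with a comparable norm. Indeed, one extends it with compact support in a large ball, and corrects the divergence in the complement of $\ov\Omega$ with Bogovskii's operator \cite[Section III.3]{Galdi}. We may thus take $v_0,v_1\in\P H^s$.

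In the definition of $F(w)$ we require $v=\P v$, and we set $f:=\pa_tv+\P\A_wv$. The graph is still closed, since $\P$ is weakly continuous on $L^2$. At a fixed point, both $\ov u$ and $\ov u+v$ have divergence-free magnetic fields. By \eqref{diff}, the magnetic component of $\A_vv$ is then the difference of two fields of the form $-\curl(V\times B)$. Therefore $\P\A_vv=\A_vv$. So $\ov u+v$ solves \eqref{mhd} for $|x|<h$, with $\dv B=0$, and we conclude by the same rescaling as before.\qed

\begin{thebibliography}{99}

\bibitem{BS} S. Benzoni-Gavage, D. Serre, \emph{Multi-dimensional Hyperbolic Partial Differential Equations}, Oxford University Press, 2007.

\bibitem{BDL} N. Burq, B. Dehman, J. Le Rousseau, Measure propagation along a $C^0$-vector field and wave controllability on a rough compact manifold, arXiv:2306.01023.

\bibitem{BurqLebeau} N. Burq, G. Lebeau, Mesures de d\'efaut de compacit\'e, application au syst\`eme de Lam\'e, Ann. Sci. \'Ecole Norm. Sup. 34 (2001), pp. 817--870.

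\bibitem{Coron92} J.-M. Coron, Global asymptotic stabilization for controllable systems without drift, Math. Control Signals Systems 5 (1992), pp. 295--312.

\bibitem{Coron} J.-M. Coron, \emph{Control and Nonlinearity}, American Mathematical Society, 2007.

\bibitem{CGW} J.-M. Coron, O. Glass, Z. Wang, Exact boundary controllability for 1-D quasilinear hyperbolic systems with a vanishing characteristic speed, SIAM J. Control Optim. 48 (2009), pp. 3105--3122.

\bibitem{Fan} K. Fan, Fixed-point and minimax theorems in locally convex topological linear spaces, Proc. Nat. Acad. Sci. U.S.A. 38 (1952), pp. 121--126.

\bibitem{Galdi} G. P. Galdi, \emph{An Introduction to the Mathematical Theory of the Navier--Stokes Equations}, 2nd ed., Springer, 2011.

\bibitem{Gerard} P. G\'erard, Microlocal defect measures, Comm. Partial Differential Equations 16 (1991), pp. 1761--1794.

\bibitem{Glass} O. Glass, On the controllability of the 1-D isentropic Euler equation, J. Eur. Math. Soc. 9 (2007), pp. 427--486.

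\bibitem{Glicksberg} I. L. Glicksberg, A further generalization of the Kakutani fixed point theorem, with application to Nash equilibrium points, Proc. Amer. Math. Soc. 3 (1952), pp. 170--174.

\bibitem{HuWang} L. Hu, Z. Wang, On boundary control of a hyperbolic system with a vanishing characteristic speed, ESAIM Control Optim. Calc. Var. 22 (2016), pp. 134--147.

\bibitem{Ivrii} V. Ivrii, \emph{Microlocal Analysis and Precise Spectral Asymptotics}, Springer, 1998.

\bibitem{KatoPonce} T. Kato, G. Ponce, Commutator estimates and the Euler and Navier--Stokes equations, Comm. Pure Appl. Math. 41 (1988), pp. 891--907.

\bibitem{Lebeau} G. Lebeau, \'Equation des ondes amorties, in \emph{Algebraic and Geometric Methods in Mathematical Physics}, Kluwer, 1996, pp. 73--109.

\bibitem{LiRao} T.-T. Li, B. P. Rao, Exact boundary controllability for quasilinear hyperbolic systems, SIAM J. Control Optim. 41 (2003), pp. 1748--1755.

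\bibitem{LiYu} T.-T. Li, L. X. Yu, Exact controllability for first order quasilinear hyperbolic systems with zero eigenvalues, Chinese Ann. Math. Ser. B 24 (2003), pp. 415--422.

\bibitem{LLWY} Z. Li, Q. L\"u, Y. Wang, H. Yang, Exact controllability for stochastic first-order multi-dimensional hyperbolic systems, arXiv:2601.18270.

\bibitem{Nersisyan} H. Nersisyan, Controllability of the 3D compressible Euler system, arXiv:0911.1446.

\bibitem{Ralston} J. Ralston, Solutions of the wave equation with localized energy, Comm. Pure Appl. Math. 22 (1969), pp. 807--823.

\bibitem{Sussmann} H. J. Sussmann, Orbits of families of vector fields and integrability of distributions, Trans. Amer. Math. Soc. 180 (1973), pp. 171--188.

\bibitem{Tao} Q. Tao, Local exact boundary controllability for the full compressible magnetohydrodynamic equations, arXiv:2611.11105.

\bibitem{Tartar} L. Tartar, H-measures, a new approach for studying homogenisation, oscillations and concentration effects in partial differential equations, Proc. Roy. Soc. Edinburgh Sect. A 115 (1990), pp. 193--230.

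\bibitem{Taylor} M. E. Taylor, \emph{Pseudodifferential Operators and Nonlinear PDE}, Birkh\"auser, 1991.

\bibitem{Yang} H. Yang, Boundary stabilization of multi-dimensional first-order quasilinear hyperbolic systems, arXiv:2610.13577.

\bibitem{Yao} P.-F. Yao, Boundary controllability for the quasilinear wave equation, arXiv:math/0603280.

\bibitem{ZhouLei} Y. Zhou, Z. Lei, Local exact boundary controllability for nonlinear wave equations, SIAM J. Control Optim. 46 (2007), pp. 1022--1051.

\bibitem{ZLH} Y. Zhuo, Z. Liu, F. Huang, A geometric characterization of boundary controllability for hyperbolic conservation laws, arXiv:2612.50524.

\end{thebibliography}
\end{document}
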